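\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}[section]
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\id}{id}
\numberwithin{equation}{section}

\begin{document}

\title[Manifolds with all billiards closed]{Manifolds with boundary all of whose billiards are closed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study compact Riemannian manifolds with smooth boundary in which every billiard trajectory that exists for all time and is never tangent to the boundary is periodic. No convexity is assumed, and no bound on the periods or on the number of reflections. We first show that the boundary is totally geodesic and that the trajectories have a common period. We then prove that the manifold is homeomorphic to a ball, that every trajectory closes after exactly two reflections, and that all trajectories and all geodesics of the boundary have the same least period. Thus the manifold is one half of a Zoll sphere. This solves a problem on geodesic billiards posed by Ivrii in 2010. As an application, on every other compact manifold with boundary the gaps between consecutive Dirichlet or Neumann frequencies tend to zero.
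\end{abstract}

\maketitle

\section{Introduction}
The study of manifolds all of whose geodesics are closed goes back to Zoll's surfaces of revolution \cite{Zoll}, and its classical results are collected in \cite{Besse}. By a theorem of Wadsley \cite{Wadsley}, the geodesics of such a manifold have a common period. The manifold is called \emph{Zoll} if they all have the same least period. Berger conjectured that this is automatic in the simply connected case. For spheres, this was proved by Gromoll and Grove \cite{GG} in dimension two and by Radeschi and Wilking \cite{RW} in dimension at least four; dimension three is treated in a recent preprint of Dittmer \cite{Dittmer}.

On a manifold with boundary, the geodesic flow is replaced by the billiard flow. Throughout the paper, $(M,g)$ is a smooth, compact, connected Riemannian manifold of dimension $n\ge2$ with nonempty smooth boundary. A billiard trajectory is \emph{regular} if it is defined on all of $\R$ and meets $\partial M$ only transversally, at a locally finite (possibly empty) set of times. We say that $(M,g)$ has \emph{all billiards closed} if every regular trajectory is periodic. The model is the round hemisphere.

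These manifolds arise in Ivrii's work on spectral asymptotics. Noting that almost nothing was known about them, he asked the following questions \cite[Problem~2.9]{Ivrii}. Are there examples really different from the hemisphere? Can the number of reflections in a period be other than two? Can the boundary be disconnected? Can there be subperiodic billiards, or subperiodic trajectories in the boundary? We answer all four.

Ivrii observed that the boundary is totally geodesic if one assumes beforehand that no trajectory coming from the interior is tangent to it, and that the number of reflections in a period is fixed \cite[Section~2.2]{Ivrii}. Without these assumptions the billiard flow is neither complete nor smoothly extendable, and Wadsley's theorem does not apply. Moreover, an open set of periodic trajectories may end abruptly at the trajectories that graze the boundary, as happens in a hemisphere with a small dent. One must therefore exclude that phase space is filled by infinitely many such sets, with unbounded periods. This is our first result.

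\begin{introthm}\label{thm:A}
Let $(M,g)$ have all billiards closed. Then $\partial M$ is totally geodesic, and every billiard trajectory issuing from the interior is regular. Moreover, these trajectories have a least common period $T$, which is also a period of every geodesic of $\partial M$.
\end{introthm}

The next result gives a negative answer to the last three questions.

\begin{introthm}\label{thm:B}
Let $(M,g)$ have all billiards closed, with least common period $T$. Then:
\begin{itemize}
\item[(i)] $M$ is homeomorphic to a closed ball; in particular, $\partial M$ is connected;
\item[(ii)] every regular trajectory has least period $T$, and it has exactly two reflections in a period;
\item[(iii)] every geodesic leaving $\partial M$ orthogonally first meets it again at time $T/2$, and does so orthogonally;
\item[(iv)] every geodesic of $\partial M$ has least period $T$.
\end{itemize}
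\end{introthm}

When $\partial M$ is totally geodesic, the double $DM$ carries a metric of class $C^2$. The first question can now be answered as follows.

\begin{introcor}\label{cor:C}
$(M,g)$ has all billiards closed if and only if $\partial M$ is totally geodesic and $DM$ is a Zoll manifold homeomorphic to a sphere. In every dimension there is an infinite-dimensional family of examples.
\end{introcor}

On a closed manifold, a single non-closed geodesic prevents the spectrum from clustering, by results of Duistermaat and Guillemin \cite{DG} and Helton \cite{Helton}. Since our hypothesis involves only regular trajectories, the same mechanism gives the following.

\begin{introcor}\label{cor:D}
Let $\lambda_1\le\lambda_2\le\cdots$ be the square roots of the Dirichlet, or of the Neumann, eigenvalues of $(M,g)$. Then $\lambda_{j+1}-\lambda_j\to0$, unless $\partial M$ is totally geodesic and $DM$ is a Zoll sphere.
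\end{introcor}

If the metric of $DM$ is assumed to be smooth, then $M$ is a Riemannian orbifold with all geodesics closed. Such orbifolds were studied by Lange \cite{Lange} and by Amann, Lange and Radeschi \cite{ALR}, and in this special case much of Theorem~\ref{thm:B} could be extracted from the Bott--Samelson theorem and the results on Berger's conjecture quoted above. We do not assume this smoothness, and our proofs of (i)--(iii) use none of those results. For (iv) we apply a theorem of \cite{RW} to $\partial M$.

By (iii), $M$ is a Zoll manifold with boundary in the sense of Longa, Piccione and Santos \cite{LPS}. That condition concerns only orthogonal geodesics and is much weaker than ours: Euclidean balls satisfy it. From \cite{LPS} we use only the argument that maximal degeneracy keeps the Morse index constant. Our category argument follows the pattern of Montgomery \cite{Montgomery} and Epstein \cite{Epstein}. The square-root singularity at a single grazing collision is well known, see \cite{Nordmark}. What we add is that the singularities of several such collisions cannot cancel, apart from a set too small to bound an open set of periodic trajectories.

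Sections~\ref{sec:islands} and~\ref{sec:grazing} prepare the proof of Theorem~\ref{thm:A}, which is given in Section~\ref{sec:geometry}. Part (i) of Theorem~\ref{thm:B} is proved in Section~\ref{sec:topology}, parts (ii) and (iii) in Section~\ref{sec:number}, and part (iv) in Section~\ref{sec:index}. The two corollaries are proved in Section~\ref{sec:examples}.

\section{The billiard flow and islands of periodic trajectories}\label{sec:islands}
We regard $M$ as a domain in a closed Riemannian manifold $\widetilde M$. Let $\pi\colon S\widetilde M\to\widetilde M$ be the unit tangent bundle, $\varphi_t$ the geodesic flow and $\alpha$ the Liouville form. Let $\rho$ be the signed distance to $\partial M$, positive inside $M$, and let $\nu=\nabla\rho$ be the inward unit normal. A unit vector $v\in S\partial M$ tangent to the boundary is \emph{concave}, \emph{flat} or \emph{convex} if $\Hess\rho(v,v)$ is positive, zero or negative, respectively.

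Let $W$ be obtained from $SM\setminus S\partial M$ by identifying each vector over $\partial M$ with its reflection. It is the union of the unit tangent bundle $Z$ of the interior of $M$ and of a hypersurface $B$, which tangential projection identifies with the open unit disk bundle of $\partial M$. Flow boxes along $B$ make $W$ a smooth connected manifold of dimension $2n-1$. In such a box $\alpha$ is the sum of $\dd t$ and the Liouville form of $B$. Hence $\alpha$ is a smooth contact form on $W$, and its Reeb flow $\Phi_t$ is the billiard flow.

This flow may be incomplete, and we denote by $\D_t\subset W$ the open set on which $\Phi_t$ is defined. The complete orbits are the regular trajectories. They have full measure \cite[Section~1.3]{SV}, so each $\D_t$ is dense.

We start with the classical fact that the period is constant in a family.

\begin{lemma}\label{lem:period}
Let $\Sigma\subset W$ be a connected hypersurface transverse to the flow, and let $\theta>0$ be a smooth function on $\Sigma$ with $\Phi_{\theta(y)}(y)=y$. Then $\theta$ is constant, and $\Phi_\theta=\id$ near $\Sigma$.
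\end{lemma}

\begin{proof}
Pulling back $\alpha$ by $y\mapsto\Phi_{\theta(y)}(y)$ gives $\alpha|_\Sigma=\alpha|_\Sigma+\dd\theta$.
\end{proof}

\begin{definition}
Consider the open set of points of $W$ having a neighborhood on which $\Phi_t$ is defined and equal to the identity for some $t>0$. Its connected components are called \emph{islands}.
\end{definition}

Each island is invariant under the flow.

\begin{lemma}\label{lem:island}
For each island $U$ there is $T_U>0$ such that, for every nonempty open $V\subset U$, we have $\Phi_t|_V=\id$ if and only if $t\in T_U\Z$. All trajectories in $U$ have the same number $N_U$ of reflections in time $T_U$. Every point of $\overline U\cap\D_{T_U}$ is fixed by $\Phi_{T_U}$.
\end{lemma}

\begin{proof}
For $z\in U$, the times $t$ such that $\Phi_t=\id$ near $z$ form an infinite cyclic group. On a connected invariant neighborhood of $z$ the flow is a circle action, hence isometric for some metric. An isometry of a connected manifold that is the identity on an open set is the identity. So this group is locally constant in $z$, and $T_U$ is its generator. The number of reflections is locally constant because $B$ is closed and transverse to the flow. The last assertion follows by continuity.
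\end{proof}

To describe the boundary of an island we must allow tangencies.

\begin{definition}
A \emph{weak trajectory} is a unit-speed curve $\gamma\colon[0,\infty)\to M$ which is a geodesic of $\widetilde M$, except at a locally finite set of times where it is transversally reflected at $\partial M$. A \emph{tangency} of $\gamma$ is a time $t$ with $\gamma'(t)\in S\partial M$.
\end{definition}

A vector has at most one weak trajectory. Since $\rho\circ\gamma\ge0$, the velocity at a tangency is never convex. If the weak trajectory of $z\in Z$ has no tangency in $[0,t]$, then $z\in\D_t$.

\begin{lemma}\label{lem:limit}
Let $U$ be an island, and let $v\in Z\cup S\partial M$ be a limit in $SM$ of points of $U\cap Z$. Then $v$ has a weak trajectory, which is $T_U$-periodic.
\end{lemma}

\begin{proof}
Let $\gamma_i$ be trajectories in $U$ with $\gamma_i'(0)\to v$. After passing to a subsequence, they converge uniformly to a $T_U$-periodic curve $\gamma$ in $M$, and their $N_U$ reflection times converge in $\R/T_U\Z$. Away from the limit times, the convergence is smooth and $\gamma$ is a unit-speed geodesic.

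Near a limit time, use Fermi coordinates $(\rho,y)$. The tangential velocities $y_i'$ are continuous at reflections and have uniformly bounded derivatives between them. Hence they converge uniformly, and $y'$ is continuous. Since the speed is one, the two one-sided normal velocities have the same absolute value. If it is zero, $\gamma$ is $C^1$ and hence a geodesic across this time. Otherwise $\gamma$ is transversally reflected, because it stays in $M$. The same convergence gives $\gamma'(0)=v$.
\end{proof}

\section{Grazing trajectories}\label{sec:grazing}
Let $z_0\in Z$ have a weak trajectory $\gamma$. For $z$ near $z_0$, and on a bounded time interval, consider the broken geodesic of $\widetilde M$ that starts at $z$, is reflected near each reflection time of $\gamma$, and ignores $\partial M$ at all other times. We call it the \emph{frozen trajectory} of $z$, and we denote its velocity at time $s$ by $\Psi_s(z)$. If $s$ is not a reflection time of $\gamma$, then $\Psi_s$ is a local diffeomorphism at $z_0$ preserving $\alpha$.

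Let $t_j$ be a concave tangency of $\gamma$. On a small closed interval $I_j$ around $t_j$, the function $s\mapsto\rho(\pi\Psi_s(z))$ has positive second derivative. So the \emph{depth}
\[
h_j(z)=-\min_{s\in I_j}\rho(\pi\Psi_s(z))
\]
is smooth near $z_0$, it vanishes at $z_0$, and
\begin{equation}\label{eq:dh}
\dd h_j=-\dd(\rho\circ\pi\circ\Psi_{t_j})\ne0\quad\text{at }z_0.
\end{equation}
If all tangencies of $\gamma$ are concave, they form a locally finite set.

\begin{definition}
A point $z_0\in Z$ is \emph{grazing} if it has a weak trajectory with at least one tangency. It is a \emph{typical} grazing point if all tangencies are concave and any two of the hypersurfaces $\{h_j=0\}$ have contact of infinite order at $z_0$.
\end{definition}

We call a set \emph{negligible} if its $(2n-2)$-dimensional Hausdorff measure is zero. Note that a hypersurface of $Z$ is not negligible.

\begin{proposition}\label{prop:typical}
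The grazing points that are not typical form a negligible set.
\end{proposition}

\begin{proof}
Fix a rational $s>0$ and a finite list of disjoint closed intervals in $(0,s)$ with rational endpoints. Starting at $z\in Z$, follow the geodesic flow of $\widetilde M$. In each interval of the list, require the current geodesic to meet $\partial M$ exactly once, transversally and at an interior time, and reflect it there. This is possible for an open set of $z$, and the velocity at time $s$ defines a local diffeomorphism from that set to $S\widetilde M$. We obtain a countable family of maps. Given a tangency of the weak trajectory of $z_0$ and a rational $s$ slightly smaller, $\Psi_s$ agrees near $z_0$ with a map of this family.

Now consider
\[
G\colon S\partial M\times\R\to S\widetilde M,\qquad G(v,u)=\varphi_u(v),
\]
whose domain has dimension $2n-2$. The submanifold $S\partial M$ is given by $\rho=0$ and $\dd\rho(v)=0$, so the geodesic vector field is tangent to it exactly at the flat vectors. Thus $G$ fails to be an immersion exactly where $v$ is flat, and by the area formula the image of this set is negligible. Taking preimages by our countable family, we see that the points with a flat tangency form a negligible set.

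Where $v$ is concave, the domain of $G$ is covered by countably many open sets on which $G$ is an embedding. Taking preimages of their images, we obtain a countable family of hypersurfaces of $Z$ such that every $\{h_j=0\}$ agrees with one of them near the corresponding point $z_0$. If a smooth function on a hypersurface has a zero of finite order, then this point is a regular zero of the function or of one of its partial derivatives. Hence the points where two of the hypersurfaces meet with finite order of contact lie in countably many submanifolds of dimension $2n-3$.
\end{proof}

The next result is the heart of the proof of Theorem~\ref{thm:A}.

\begin{proposition}\label{prop:kick}
Let $z_0$ be a typical grazing point. There is a smooth curve $\delta\mapsto z_\delta$ in $Z$, starting at $z_0$, with the following properties:
\begin{itemize}
\item[(i)] for each $t>0$, we have $z_\delta\in\D_t$ for all small $\delta>0$;
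\item[(ii)] there is no island $U$ such that $z_\delta\in\overline U$ for all small $\delta>0$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $t_1<t_2<\cdots$ be the tangencies of the weak trajectory $\gamma$ of $z_0$. Put $v_j=\gamma'(t_j)$ and $a_j=\Hess\rho(v_j,v_j)>0$, and use coordinates centered at $z_0$. Since $z_0$ is typical,
\begin{equation}\label{eq:contact}
h_j(z)=\big(c_j+O(|z|)\big)\,h_1(z)+O(|z|^3),\qquad c_j\ne0,\quad c_1=1.
\end{equation}
Let $Y_j\in T_{z_0}Z$ be the vector that $\dd\Psi_{t_j}$ sends to the vertical lift $\nu^{\mathrm v}$ of $\nu$ at $v_j$. We have $\alpha(\nu^{\mathrm v})=0$ and $\dd\alpha(\nu^{\mathrm v},\cdot)=\dd(\rho\circ\pi)$. By \eqref{eq:dh}, it follows that $\alpha(Y_j)=0$ and $\dd\alpha(Y_j,\cdot)=-\dd h_j$. As $\dd\alpha$ is nondegenerate on $\ker\alpha$,
\begin{equation}\label{eq:parallel}
Y_j=c_jY_1,\qquad Y_1\neq0.
\end{equation}

We first describe one passage near a tangency. Suppose that a billiard trajectory enters the time interval $I_j$ along the frozen trajectory of a point $z$ near $z_0$. If $h_j(z)<0$, it does not meet $\partial M$ during $I_j$. If $h_j(z)>0$, it hits $\partial M$ transversally at a time $s_*$, with velocity $w$ and normal speed $\omega>0$. It leaves with velocity $w+2\omega\nu$, and by the convexity of $\rho$ along it there is no further contact during $I_j$. From then on it follows the frozen trajectory of
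\[
z'=\Psi_{s_*}^{-1}(w+2\omega\nu).
\]
As $z\to z_0$, we have $s_*\to t_j$. Along the frozen trajectories of both $z$ and $z'$, the second derivative of $\rho$ is $a_j+o(1)$ between $s_*$ and the time of the minimum. Therefore
\[
\omega^2=\big(2a_j+o(1)\big)h_j(z)=\big(2a_j+o(1)\big)h_j(z').
\]
Since $z=\Psi_{s_*}^{-1}(w)$, we conclude that
\begin{equation}\label{eq:kick}
z'=z+2\sqrt{2a_jh_j(z)}\,\big(Y_j+o(1)\big),\qquad h_j(z')=\big(1+o(1)\big)h_j(z).
\end{equation}

Choose $e$ with $\dd h_1(e)=1$ and set $z_\delta=\delta e$. In bounded time and outside the intervals $I_j$, the frozen trajectories of points near $z_0$ are billiard trajectories. We claim that, for fixed $j$ and small $\delta>0$, the trajectory of $z_\delta$ has only transversal reflections up to the end of $I_j$, and then follows the frozen trajectory of a point $z^j$ with
\begin{equation}\label{eq:induction}
z^j=b_j\sqrt\delta\,Y_1+o(\sqrt\delta),\qquad h_1(z^j)=\delta+o(\delta).
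\end{equation}
These relations hold for $z^0=z_\delta$, with $b_0=0$. If they hold for $j-1$, then $|z^{j-1}|^3=O(\delta^{3/2})$, so \eqref{eq:contact} gives $h_j(z^{j-1})=c_j\delta+o(\delta)$. If $c_j<0$ there is no reflection, so $z^j=z^{j-1}$ and $b_j=b_{j-1}$. If $c_j>0$, then \eqref{eq:parallel} and \eqref{eq:kick} give the first relation with
\[
b_j=b_{j-1}+2c_j\sqrt{2a_jc_j}.
\]
They also give $h_j(z^j)=c_j\delta+o(\delta)$, and the second relation follows from \eqref{eq:contact}. This proves the claim, and hence (i). Note that $b_j\ge b_1>0$ for all $j\ge1$.

Suppose that $z_\delta\in\overline U$ for all small $\delta>0$. Then $z_0\in\overline U$, so $\gamma$ is $T_U$-periodic by Lemma~\ref{lem:limit}. It therefore has $q\ge1$ tangencies in $(0,T_U)$, and $\Psi_{T_U}(z_0)=z_0$. By (i) and Lemma~\ref{lem:island},
\[
\delta e=\Phi_{T_U}(z_\delta)=\Psi_{T_U}(z^q)=b_q\sqrt\delta\;\dd\Psi_{T_U}(Y_1)+o(\sqrt\delta).
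\]
This is impossible for small $\delta$, which proves (ii).
\end{proof}

\section{Geometry of manifolds with all billiards closed}\label{sec:geometry}
For an island $U$, let $\widehat U$ be the interior of its closure in $W$. These open sets are pairwise disjoint. Consider the closed set
\[
X=W\setminus\bigcup_U\widehat U .
\]
It contains $\partial\widehat U$ for every island $U$. The sets $\overline U$, $\widehat U$ and $X$ are invariant under the flow wherever it is defined, and $X$ is invariant under $v\mapsto-v$. We will show that $X$ is empty, by excluding two kinds of local behavior.

\begin{lemma}\label{lem:singular}
If an open set $O\subset Z$ meets $X$, then $X\cap O\cap\D_t\ne\emptyset$ for every $t\neq0$.
\end{lemma}

\begin{proof}
Suppose not. Reversing velocities and shrinking $O$, we may assume that $t>0$ and that $O$ is a coordinate ball. Since $\D_t$ is dense, $O$ meets some $\widehat U$. Since $O$ meets $X$, it is not contained in $\overline U$. Take a small ball in $O\cap\widehat U$ and a translate of it in $O\setminus\overline U$. The parallel segments joining corresponding points all meet $\partial\widehat U$. So a linear projection of $O\cap\partial\widehat U$ contains an open subset of $\R^{2n-2}$, and $O\cap\partial\widehat U$ is not negligible.

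Every point of this set has a weak trajectory, by Lemma~\ref{lem:limit}, and is grazing because it does not lie in $\D_t$. By Proposition~\ref{prop:typical}, one of them is typical. Let $z_\delta$ be the curve of Proposition~\ref{prop:kick}. For small $\delta>0$ it lies in $O\cap\D_t$, so it avoids $X$. Being connected, it lies in a single set $\widehat{U'}$. This contradicts Proposition~\ref{prop:kick}(ii).
\end{proof}

Let $P_k$ be the set of points having a period in $(0,k]$. It is relatively closed in $\D_k$.

\begin{lemma}\label{lem:periodic}
If an open set $O\subset Z$ meets $X$, then $X\cap O\not\subset P_k$ for every $k>0$.
\end{lemma}

\begin{proof}
Suppose that $z_0\in X\cap O\subset P_k$. Let $\Sigma\subset O$ be a small transversal through $z_0$, and let $f$ be the germ of the Poincar\'e map. We observe that
\begin{itemize}
\item[$(*)$] for each $C>0$, some iterate of $f$ fixes all points of $P_C\cap\Sigma$ near $z_0$.
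\end{itemize}
Indeed, a period at most $C$ of a point close to $z_0$ is close to $j$ times the least period of $z_0$, with $j\ge1$ bounded in terms of $C$, and then the point is fixed by $f^j$.

So there are an iterate $F$ of $f$ and a coordinate ball $\Sigma'\subset\Sigma$ around $z_0$ such that $F$ fixes $X\cap\Sigma'$ pointwise. We may assume that the return time $\theta$ of $F$ is bounded on $\Sigma'$ by a constant $C\ge k$. We claim that $T_U\le C$ whenever $\widehat U$ meets $\Sigma'$.

Since $z_0\notin\widehat U$, the set $\widehat U\cap\Sigma'$ has a boundary point $y$ in $\Sigma'$. It lies in $X$, so it is periodic, and both $\theta(y)$ and $T_U$ are periods of $y$. Hence $a\theta(y)\in T_U\Z$ for some integer $a\ge1$. By Lemma~\ref{lem:island}, $F^a=\id$ on $\overline U\cap\Sigma'$ near $y$. By continuity, $A=\dd F(y)$ satisfies $A^a=I$. In coordinates centered at $y$, Bochner's average
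\[
\chi=\frac1a\sum_{i=0}^{a-1}A^{-i}F^i
\]
is a local diffeomorphism, and $\chi\circ F=A\circ\chi$ on $\overline U\cap\Sigma'$ near $y$. The points of $\partial\widehat U\cap\Sigma'$ are fixed by $F$, so near $y$ they lie in $\chi^{-1}(\ker(A-I))$.

If $A\ne I$, this submanifold has codimension at least two, because $A$ is symplectic and of finite order. Its complement in a suitable neighborhood of $y$ is then connected, meets $\widehat U$, and avoids $\partial\widehat U$. So $\overline U$ contains a neighborhood of $y$ in $\Sigma'$, and by invariance one in $W$. This contradicts $y\notin\widehat U$. Hence $A=I$, and $F=\id$ on $\widehat U\cap\Sigma'$ near $y$. By Lemmas~\ref{lem:period} and~\ref{lem:island}, $\theta$ is a multiple of $T_U$ there, which proves the claim.

The points of $\Sigma'$ near $z_0$ lie in $\D_C$. By the claim and Lemma~\ref{lem:island}, they all belong to $P_C$, whether or not they lie in $X$. By $(*)$ and Lemma~\ref{lem:period}, $z_0$ lies in an island. This contradicts $z_0\in X$.
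\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By hypothesis, $W$ is the union of the sets $W\setminus\D_k$, $W\setminus\D_{-k}$ and $P_k$, for $k=1,2,\dots$, and each of them is a countable union of closed sets. If $X$ were nonempty, it would meet $Z$, and by Baire's theorem one of these sets would contain a nonempty relatively open subset of $X\cap Z$. Lemmas~\ref{lem:singular} and~\ref{lem:periodic} exclude this. So $X=\emptyset$ and, since $W$ is connected, a single island $U$ is dense. Put $T=T_U$.

By Lemma~\ref{lem:limit}, every vector in $Z\cup S\partial M$ has a $T$-periodic weak trajectory. In particular, there are no convex vectors. If there were a concave vector, then flowing the nearby vectors of $S\partial M$ backwards for short times would give a hypersurface of grazing points. One of them would be typical, contradicting Proposition~\ref{prop:kick}(ii) because $\overline U=W$. Thus all vectors are flat, that is, $\partial M$ is totally geodesic.

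Consequently a weak trajectory with a tangency is a geodesic of $\partial M$. These geodesics are therefore $T$-periodic, and every point of $W$ is regular and $T$-periodic.
\end{proof}

\section{Topology of manifolds with all billiards closed}\label{sec:topology}
In this section and the next two, $(M,g)$ has all billiards closed. We have shown that $W$ is a single island. So all regular trajectories have the same number $N$ of reflections in time $T$, and $N\ge1$ because $B\ne\emptyset$. The first return time $\tau\colon B\to(0,T]$ and the billiard map $\beta\colon B\to B$ are smooth, $\beta$ is symplectic, and $\beta^N=\id$.

\begin{proposition}\label{prop:ball}
$M$ is contractible and $\partial M$ is homotopy equivalent to $S^{n-1}$. Moreover, $M$ is homeomorphic to a closed ball.
\end{proposition}

\begin{proof}
The flow identifies $Z$ with $\{(\xi,s):\xi\in B,\ 0<s<\tau(\xi)\}$. So $Z$ is homotopy equivalent to $\partial M$, which has dimension $n-1$. Let $\mathcal A$ be a local system on $M$, and let $\mathfrak o$ be the orientation system. The Gysin sequence of the sphere bundle $Z$ contains
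\[
H^{j+n-1}(Z;\mathcal A\otimes\mathfrak o)\longrightarrow H^j(M;\mathcal A)\longrightarrow H^{j+n}(M;\mathcal A\otimes\mathfrak o).
\]
For $j\ge1$ the outer groups vanish, so $H^j(M;\mathcal A)=0$. A group whose first cohomology vanishes for all coefficient modules is trivial. Hence $M$ is simply connected and acyclic, and so it is contractible. It follows that $\partial M\simeq Z\simeq S^{n-1}$ and $DM\simeq S^n$. By the generalized Poincar\'e conjecture, both are topological spheres. By the generalized Schoenflies theorem, $M$ is a topological ball.
\end{proof}

For the related fact that convex manifolds without closed geodesics are contractible, see \cite{Thorbergsson}.

\section{The number of reflections}\label{sec:number}
A \emph{normal chord} is a nonconstant geodesic in $M$ orthogonal to $\partial M$ at both ends. It does not meet $\partial M$ in between, since $\partial M$ is totally geodesic. Traversed back and forth, it is a regular trajectory. As every regular trajectory has $N$ reflections in time $T$,
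\begin{equation}\label{eq:length}
\text{all normal chords have length }\ell=T/N.
\end{equation}
We now use the principle of Lusternik and Schnirelmann that coinciding critical values force a large critical set; compare its use for closed geodesics in \cite{MS}.

We work with broken geodesics, as in \cite[\S16]{Milnor}. Since $\Hess\rho$ vanishes along $\partial M$, we have $|(\rho\circ\gamma)''|\le C|\rho\circ\gamma|$ for unit-speed geodesics near $\partial M$. By Sturm comparison, there is $\varepsilon>0$, smaller than the injectivity radius of $\widetilde M$, such that geodesic segments of length at most $\varepsilon$ with ends in $M$ stay in $M$. On $\partial M\times\widetilde M^{m-1}\times\partial M$, put
\[
E(x_0,\dots,x_m)=\sum_{i=1}^m\mathrm{dist}(x_{i-1},x_i)^2,\qquad \Omega=\{E<\varepsilon^2\}\cap M^{m+1}.
\]
For $0<i<m$, the $i$-th component of $-\nabla E$ is $2\exp_{x_i}^{-1}x_{i-1}+2\exp_{x_i}^{-1}x_{i+1}$. At a point of $\Omega$ with $x_i\in\partial M$, its product with $\nu$ is nonnegative. Hence the flow $\eta_s$ of $-\nabla E$ preserves $\Omega$ for $s\ge0$.

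Take $m$ large. By \eqref{eq:length}, the critical points in $\Omega$ are the constant configurations, where $E=0$, and the set $K$ of evenly subdivided normal chords, where $E=c:=\ell^2/m$.

Since $M$ is contractible, any $p,q\in\partial M$ can be joined through the interior by a path that depends smoothly on $(p,q)$. Subdividing these paths, and increasing $m$ if necessary, we obtain a smooth map $\sigma$ from $\partial M\times\partial M$ to the interior of $\Omega$ with $(x_0,x_m)\circ\sigma=\id$. Put $\sigma_s=\eta_s\circ\sigma$. Finally, fix $\delta>0$ so small that $x_0$ and $x_m$ are homotopic as maps $\Omega\cap\{E<\delta\}\to\partial M$.

\begin{proposition}\label{prop:chords}
Every point of $\partial M$ is the initial point of a normal chord.
\end{proposition}

\begin{proof}
Suppose that no normal chord starts at $p$. Let $Q$ be the compact set of $w\in\partial M\times\partial M$ such that $E(\sigma_sw)\ge c$ for all $s$. On $Q$, the function $E\circ\sigma_s$ decreases to $c$, uniformly by Dini's theorem. Outside $Q$, it decreases to $0$.

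The compact set $\Omega\cap\{x_0=p,\ E=c\}$ contains no critical point. So, for some $c'>c$, we have $E\circ\eta_1<c$ on $\Omega\cap\{x_0=p,\ c\le E\le c'\}$. It follows that, for large $s$, the open set $A_1=\{x_0\circ\sigma_s\ne p\}$ contains $Q$. For large $s'$, the open set $A_2=\{E\circ\sigma_{s'}<\delta\}$ contains the compact complement of $A_1$.

Let $u_1,u_2$ be the pullbacks of the generator of $H^{n-1}(\partial M;\Z_2)$ by the two projections. On $A_1$ the first projection is homotopic to a map that misses $p$, so $u_1$ vanishes there. On $A_2$ the two projections are homotopic, so $u_1+u_2$ vanishes there. Since $A_1$ and $A_2$ cover $\partial M\times\partial M$, we get $u_1\smile(u_1+u_2)=0$. But this class equals $u_1\smile u_2\ne0$.
\end{proof}

\begin{theorem}\label{thm:two}
The billiard map $\beta$ is an involution without fixed points, and $N=2$.
\end{theorem}

\begin{proof}
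By Proposition~\ref{prop:chords}, $\beta$ preserves the zero section $\partial M\subset B$, and $\beta^2$ fixes it pointwise. At a point of the zero section, $\dd\beta^2$ is symplectic and is the identity on a Lagrangian subspace, so it is unipotent. Since it has finite order, it is the identity. Now $\beta$ is an isometry for some metric on the connected manifold $B$, so $\beta^2=\id$.

There is no fixed point on the zero section. Indeed, it would give a normal chord with $\gamma(\ell-t)=\gamma(t)$, and hence $\gamma'(\ell/2)=0$. The inclusion $\partial M\to B$ is equivariant and is a homotopy equivalence, so
\[
H^*_{\Z_2}(B;\Z_2)\cong H^*(\partial M/\beta;\Z_2),
\]
which vanishes in high degrees. A fixed point in $B$ would give a section of the Borel fibration, and $H^*(\R P^\infty;\Z_2)$ would inject in this ring. So $\beta$ has no fixed point.

Every regular trajectory therefore closes for the first time after two reflections, and its least period is $2T/N$. Since $T$ is the least common period, $N=2$.
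\end{proof}

Together with \eqref{eq:length} and Proposition~\ref{prop:chords}, this proves parts (ii) and (iii) of Theorem~\ref{thm:B}.

\section{Morse index and geodesics of the boundary}\label{sec:index}
In Fermi coordinates the metric of $DM$ is $\dd\rho^2+g_{|\rho|}$, with $\partial_\rho g_\rho=0$ at $\rho=0$. So it is of class $C^2$, its curvature is continuous, and its geodesic flow is of class $C^1$, with linearization given by Jacobi fields. Since $N$ is even, this flow has period $T$. Let $r$ be the reflection of $DM$. For a unit vector $v$, let $\gamma_v\colon\R/T\Z\to DM$ be the corresponding closed geodesic. Its \emph{index} is the index of the form
\[
I(V,V)=\int\Big(|V'|^2-g\big(R(V,\gamma_v')\gamma_v',V\big)\Big)\,\dd t
\]
on periodic normal fields of class $H^1$.

\begin{proposition}\label{prop:index}
Every $\gamma_v$ has index $n-1$.
\end{proposition}

\begin{proof}
We first argue as in \cite[Section~3]{LPS}. All normal Jacobi fields along $\gamma_v$ are periodic, so the nullity has the maximal value $2n-2$ for every $v$. The eigenvalues of $I$ depend continuously on $v$, and none can change sign while the nullity is constant. Hence the index does not depend on $v$.

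We compute it for a doubled normal chord. The periodic fields split into those that are even and those that are odd under $r$. The even ones correspond to arbitrary normal fields along the chord, and the odd ones to those that vanish at both ends. Let $k$ and $k_0$ be the indices of $I$ on these two spaces, so that the total index is $k+k_0$. The two kernels consist of Jacobi fields with $J'(0)=0$ and with $J(0)=0$, respectively. Each has dimension at most $n-1$, hence exactly $n-1$.

We claim that $k\le n-1$. Since $\partial M$ is totally geodesic, $I$ on the first space is the second variation of the chord with free ends. So the Hessian of $E$ along $K\cong\partial M$ has index $k$ and nullity $n-1$. Thus $K$ is a nondegenerate critical manifold, and its stable manifold has codimension $k$. If $k\ge n$, a small perturbation of $q\mapsto\sigma(p,q)$, with $p$ fixed, misses this stable manifold. The flow then carries it into $\{E<\delta\}$. This makes the identity of $\partial M$ homotopic to a constant, which is absurd.

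Finally, we compare the two spaces as in \cite{Filonov}. The second contains a subspace of dimension $k_0+n-1$ on which $I\le0$. It meets the kernel of $I$ on the first space trivially, and $I\le0$ on their sum. Therefore $k_0+2(n-1)\le k+(n-1)$. Together with $k\le n-1$, this gives $k_0=0$ and $k=n-1$.
\end{proof}

We will use the following results of Radeschi and Wilking, stated in the introduction of \cite{RW}. Let $Y$ be a closed, simply connected, spin Riemannian manifold all of whose geodesics are closed, and let $\Lambda Y$ be its free loop space. Then the energy on $\Lambda Y$ is a Morse--Bott function with orientable negative bundles, and it is perfect for $H^*_{S^1}(\Lambda Y,Y;\Q)$. In particular, the dimension of $H^j_{S^1}(\Lambda Y,Y;\Q)$ is at least the number of connected critical manifolds of positive energy and index $j$.

\begin{theorem}\label{thm:boundary}
Every geodesic of $\partial M$ has least period $T$.
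\end{theorem}

\begin{proof}
Suppose that some geodesic of $Y=\partial M$ has least period $T/a$, with $a\ge2$.

Assume first that $n\ge3$. For $v\in S\partial M$, the field $\nu$ is parallel along $\gamma_v$, and by the Codazzi equation the form $I$ splits. One summand is the index form of $\gamma_v$ in $Y$. The other is the form of a scalar periodic Schr\"odinger operator for which zero is a double eigenvalue. The lowest eigenvalue of such an operator is simple, so it is negative. By Proposition~\ref{prop:index}, the closed geodesics of length $T$ have index at most $n-2$ in $Y$. The index does not decrease under iteration, so the same bound holds for our geodesic of length $T/a$. This gives two distinct critical manifolds of index at most $n-2$ in $\Lambda Y$.

On the other hand, $Y$ is a homotopy sphere of dimension $n-1\ge2$, so it is simply connected and spin. The group $H^j(\Lambda Y,Y;\Q)$ vanishes for $j<n-2$ and is $\Q$ for $j=n-2$. By the Gysin sequence, the same holds in equivariant cohomology. So there is at most one such critical manifold, a contradiction.

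Now let $n=2$. The geodesic flow $\psi_t$ of $DM$ is a circle action on the unit tangent bundle, which is $\R P^3$. By Theorem~\ref{thm:two}, it is free outside the two orbits tangent to $\partial M$. If an odd prime $p$ divides $a$, the fixed set of $\Z_p$ consists of these two circles. This contradicts Smith's theorem that the fixed set of a $\Z_p$-action on a mod $p$ homology sphere is a mod $p$ homology sphere \cite[Chapter~III]{Bredon}.

So $a$ is even, and the involution $\psi_{T/2}$ fixes each $v\in S\partial M$. On the plane of normal Jacobi fields it acts with determinant one, hence by $\pm1$, while $\dd r$ acts by $-1$. Thus one of the $C^1$ involutions $\psi_{T/2}$ and $\dd r\circ\psi_{T/2}$, call it $f$, has a fixed point with trivial differential. Near such a point, $\id+f$ is an $f$-invariant chart, so $f=\id$ there. The set of such points is therefore open and closed, and $f=\id$ everywhere. Then the billiard flow has period $T/2$, a contradiction.
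\end{proof}

This completes the proof of Theorem~\ref{thm:B}.

\section{Examples and spectral gaps}\label{sec:examples}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
If $\partial M$ is totally geodesic, the folding map $DM\to M$ takes the geodesics not contained in $\partial M$ to the regular billiard trajectories. So the equivalence follows from Theorems~\ref{thm:A} and~\ref{thm:B}. For the examples, let $h\colon(-1,1)\to(-1,1)$ be smooth, odd and compactly supported. The metric
\[
\big(1+h(\cos t)\big)^2\dd t^2+\sin^2t\;g_{S^{n-1}},\qquad 0\le t\le\pi,
\]
is a Zoll metric on $S^n$, by the construction of Zoll and Weinstein \cite[Chapter~4]{Besse}. A reflection of $S^{n-1}$ induces an isometry, and either side of its fixed hypersurface has all billiards closed.
\end{proof}

\begin{remark}
Ivrii notes that his questions also make sense for billiards with a potential. There the answers are different. For the Hamiltonian $|\xi|^2+\frac14N^2x_1^2+x_2^2+\dots+x_n^2$ on the half-space $x_1>0$, the billiard flow has period $\pi$, with $N$ reflections in a period, for any $N\ge1$.
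\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
By Corollary~\ref{cor:C}, we may assume that some $z\in Z$ is regular and not periodic. Fix $\varepsilon>0$. Let $\zeta\ne0$ be a real Schwartz function with compactly supported Fourier transform, and put $f(s)=(\varepsilon^2-s^2)\zeta(bs)^2$, with $b$ so large that $\int f>0$. Choose $L$ such that $\widehat f$ is supported in $(-L,L)$.

Given a small $\delta>0$, there is a neighborhood $\Gamma\subset\D_L\cap\D_{-L}$ of $z$ such that $\Phi_t(\Gamma)\cap\Gamma=\emptyset$ for $\delta\le|t|\le L$. Let $A$ be a classical pseudodifferential operator of order zero, elliptic at $z$, with microsupport in $\Gamma$ and kernel supported near $(\pi(z),\pi(z))$. If $\phi_j$ are orthonormal eigenfunctions, then
\[
\operatorname{tr}\big(A\cos(t\sqrt\Delta)A^*\big)=\sum_j\|A\phi_j\|^2\cos(t\lambda_j).
\]
Singularities of waves propagate along transversally reflected rays (see \cite[Section~24.2]{Hormander} and \cite{SV}), so this distribution is smooth for $\delta\le|t|\le L$. By finite propagation speed, it agrees for $|t|<2\delta$ with the corresponding trace on $\widetilde M$, which is singular there only at $t=0$. The local Weyl law \cite[Section~29.1]{Hormander} then gives
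\[
\sum_j\|A\phi_j\|^2f(\lambda_j-\mu)=C\mu^{n-1}\int f+o(\mu^{n-1})\qquad(\mu\to\infty),
\]
with $C>0$. Since $f\le0$ outside $(-\varepsilon,\varepsilon)$, the interval $(\mu-\varepsilon,\mu+\varepsilon)$ contains some $\lambda_j$ for every large $\mu$.
\end{proof}

\end{document}
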